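\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\p{\partial}
\def\cF{{\mathcal F}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title{Semipositive Classes on Hyperk\"ahler Manifolds\\ and Monge-Amp\`ere Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

This paper asks which nef classes of volume zero on a compact hyperk\"ahler manifold contain a smooth semipositive form. We show that, apart from countably many rays, none does. For real divisor classes on K3 surfaces we obtain the complete answer. A form of this kind solves a homogeneous complex Monge-Amp\`ere equation. Our results come from the foliation attached to that equation and from the curvature of its normal bundle along the leaves.

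\subsection{Nef classes and semipositive forms}

A class $\alpha\in H^{1,1}(X,\RR)$ on a compact K\"ahler manifold is {\it nef} if it is a limit of K\"ahler classes. It is {\it semipositive} if it contains a smooth form $\theta\ge0$. Semipositive classes are nef, and Demailly, Peternell and Schneider \cite{DPS} showed that the converse fails in general. On manifolds with trivial canonical bundle, semipositivity is a transcendental counterpart of abundance, and the problem is to decide which nef classes have it.

We call $X$ {\it hyperk\"ahler} if it is simply connected and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Its dimension is written $2n$, so that $n=1$ gives the K3 surfaces. Let $q$ be the Beauville-Bogomolov-Fujiki form on $H^2(X)$. A nef class $\alpha$ is {\it big} if $q(\alpha)>0$, and {\it parabolic} if $\alpha\ne0$ and $q(\alpha)=0$. We call $\alpha$ {\it rational} if it is a real multiple of an element of $H^2(X,\QQ)$, and {\it irrational} otherwise.

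Verbitsky studied semipositive parabolic classes in connection with the SYZ conjecture \cite{V2} and with degenerate twistor deformations \cite{V3}. On K3 surfaces, Filip and Tosatti \cite{FT1} proved that a nef class is semipositive whenever it is big or rational. They also found irrational parabolic classes which are not semipositive. Their examples are eigenvectors of automorphisms of positive entropy, and the arguments are dynamical; see also the Kummer rigidity theorems of \cite{CD, FT2}. For large families of irrational classes it is known that the class contains only one closed positive current \cite{FT3, SSV}, but this does not decide whether that current is smooth. Koike \cite{Koi} studied the opposite situation, a class of numerical dimension one with more than one smooth semipositive representative. As far as we know, the general irrational parabolic class has remained open, even on K3 surfaces.

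Our main result is the following.

\begin{theo}\label{th:main}
Let $\alpha$ be a semipositive parabolic class on a compact hyperk\"ahler manifold $X$. Then there is a subspace $\Lambda\subset H^2(X,\QQ)$ such that
\[
q|_\Lambda=0\qquad\text{and}\qquad \alpha\in\Lambda\otimes\RR .
\]
Moreover, if $\alpha$ is irrational, it contains more than one closed positive current.
\end{theo}

In particular, the unique currents in the irrational classes of \cite{FT3, SSV} are never smooth. Write $NS(X)_\RR$ for the real span of the integral $(1,1)$-classes.

\begin{cor}\label{cor:count}
On a compact hyperk\"ahler manifold, the semipositive parabolic classes lie on at most countably many rays. Those which belong to $NS(X)_\RR$ are rational.
\end{cor}

\begin{cor}\label{cor:k3}
On a K3 surface $X$, a nef class in $NS(X)_\RR$ is semipositive if and only if it is big or rational.
\end{cor}

One cannot require $\dim\Lambda=1$ in Theorem \ref{th:main}. The K3 surfaces glued by Koike and Uehara \cite{KU} contain an open set carrying a proper pluriharmonic function $v$, with values in an interval, whose level sets are real $3$-tori with dense complex leaves. If $b\ge0$ is a bump function on the interval, then $b(v)\,dv\wedge d^cv$ is smooth, closed, semipositive and of square zero. Its class is irrational. Otherwise it would be a multiple of the fibre class of an elliptic fibration, and the leaves would be compact.

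Two matters are not decided here. We do not determine which of the countably many irrational rays allowed by Theorem \ref{th:main} are semipositive; by Corollary \ref{cor:count} these lie outside $NS(X)_\RR$. We also do not address the semipositivity of rational classes for $n\ge2$, which belongs to the SYZ problem.

\subsection{The foliation of a degenerate form}

Let $\theta\geq0$ be a smooth closed $(1,1)$-form with maximal rank $p<\dim X$, and let $U$ be the open set where the rank equals $p$. Local potentials of $\theta$ satisfy $(dd^c\phi)^{p+1}=0$. On $U$, the kernel $\cF$ of $\theta$ defines a smooth foliation with complex leaves, the Monge-Amp\`ere foliation of Bedford and Kalka \cite{BK}. (For potentials of low regularity see \cite{Du, YY}.) In general $\cF$ is not a holomorphic subbundle of the tangent bundle. Bedford and Burns \cite{BB, Bu} found that this failure is measured by the curvature of the normal bundle along the leaves.

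Chen and Tian \cite{CT} used this foliation to obtain global information on compact manifolds, and we take two ideas from their work. The first is to integrate the curvature of the normal bundle over all leaves; in their setting the result is the Laplacian of the K-energy. The second is to bound the area of holomorphic discs by integrating the Laplacian of a potential. We do not use the existence statements of \cite{CT}, for which see \cite{RWN}. The first idea leads to the following theorem.

\begin{theo}\label{th:holo}
Let $X$ be a compact K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\RR)$, and let $\theta$ be any smooth closed semipositive $(1,1)$-form on $X$. Then the kernel of $\theta$ is a holomorphic foliation on the set where $\theta$ has maximal rank.
\end{theo}

\subsection{An approach to Theorem \ref{th:main}}

Let $X$ be hyperk\"ahler, let $\theta\ge0$ represent a parabolic class $\alpha$, and fix a K\"ahler form $\omega$. We will see that $p=n$. Let $\mu$ be the probability measure proportional to $\theta^n\wedge\omega^n$.

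By Theorem \ref{th:holo}, every point of $U$ has a neighborhood on which $\theta=w^*\theta_0$. Here $w$ is a holomorphic submersion whose fibres are the plaques of $\cF$, and $\theta_0$ is a K\"ahler form on an open set of $\CC^n$. We call such a neighborhood a {\it foliation chart}.

\begin{defi}
The transverse Ricci form is the form $\rho$ on $U$ which equals $w^*{\rm Ric}(\theta_0)$ in each foliation chart. A subset of $X$ is saturated if its intersection with $U$ is a union of leaves.
\end{defi}

The norm of $\rho$ with respect to $\theta$ is a smooth function on $U$, constant on each leaf. If this function is constant on $U$, the next theorem applies.

\begin{theo}\label{th:ricci}
If $-C\theta\le\rho\le C\theta$ on $U$ for some constant $C$, then $\alpha$ is rational.
\end{theo}

If it is not constant, then $U$ contains two disjoint saturated open sets, and we use the two theorems below.

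\begin{theo}\label{th:sep}
Suppose that $U$ contains two disjoint nonempty saturated open sets. Then $X$ carries a nonconstant $\theta$-plurisubharmonic function, and there are disjoint compact saturated sets $K_1,K_2\subset X$ with $\mu(K_1)>0$ and $\mu(K_2)>0$.
\end{theo}

\begin{theo}\label{th:class}
For every saturated Borel set $K$, the current $\one_K\theta^n$ is closed on $X$, and its class is $\mu(K)\alpha^n$.
\end{theo}

Thus $\alpha^n$ is carried by each of two disjoint compact sets. Being carried by a given compact set is a linear condition defined over $\QQ$, so it passes to the Galois conjugates of $\alpha^n$. Their products must then vanish, and this produces $\Lambda$.

\subsection{Ideas for the proof of Theorem \ref{th:sep}}

The difficulty is that we know nothing about $\p U$. Two disjoint families of leaves could accumulate on the same part of it, and a function on $U$ which is constant on leaves need not extend continuously to $X$.

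We first show that the leaves are flat and complete. A holomorphic transversal can therefore be pushed along the leaves for an arbitrary distance $R$. An area estimate shows that, on average, it is stretched by a factor of at most $O(R)$. Averaging a bump function over these transversals then gives a function which is constant on leaves and lies in $W^{1,2}(X)$, across $\p U$.

Such a function has bounded normalized energy for the collapsing metrics $\theta+t\omega$. We test a Monge-Amp\`ere equation against it and obtain a nonconstant $\theta$-plurisubharmonic function $\varphi$. An envelope provides a second such function $\psi$ with $\varphi+\psi\le0$. The sets $K_1$ and $K_2$ are superlevel sets of $\varphi$ and $\psi$.

\subsection{Organization}

Section 2 proves Theorem \ref{th:holo}. Section 3 treats the leaves on a hyperk\"ahler manifold and constructs the Sobolev function. Theorems \ref{th:sep}, \ref{th:class} and \ref{th:ricci} are proved in Sections 4, 5 and 6, in that order. Section 7 deduces the main results.

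We write $dd^c=\sqrt{-1}\p\bar\p$, and $\omega_t=\theta+t\omega$ for $0<t\le1$. The positive constants $C$ and $c$ may change from line to line, but they never depend on $t$ or $R$.

\section{Curvature along the leaves}

In this section $(X,\omega)$ is a compact K\"ahler manifold of dimension $m$, and $\theta$ has maximal rank $p$. We assume $0<p<m$, the other cases of Theorem \ref{th:holo} being trivial, and we set $d=m-p$. The restriction of $N=T^{1,0}U/\cF$ to a leaf is the holomorphic normal bundle of that leaf, and $\theta$ is a Hermitian metric on it.

\subsection{The local formula}

Let $-S$ be the curvature form of $(\det N,\theta)$ along the leaves. The following computation is that of \cite{BB} and \cite[Section 4]{CT}.

\begin{lem}\label{lem:local}
We have $S\ge0$. If $S=0$ on every leaf, then $\cF$ is holomorphic.
\end{lem}

\begin{proof}
Choose local holomorphic coordinates $(z,w)\in\CC^d\times\CC^p$ in which the leaves are graphs over $z$. Write $\p_j=\p/\p w^j$, and let $g_{j\bar k}$ be the coefficients of $\theta$ in the $w$ directions. Then $S=dd^c\log\det g$ on each leaf.

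For a constant vector $v\in\CC^d$, let $V=\sum v^a\p/\p z^a+\eta^j\p_j$ be its lift to $\cF$. The functions $\eta^j$ are holomorphic along the leaves, so $\bar V\eta^j=0$. Since $\theta$ is closed and $\iota_V\theta=0$, we have ${\mathcal L}_V\theta=0$. Evaluating this on $(\p_j,\p_{\bar k})$ and on $(\p_{\bar j},\p_{\bar k})$ gives
\[
Vg_{j\bar k}=-g_{l\bar k}\,\p_j\eta^l,\qquad g_{l\bar k}\,\p_{\bar j}\eta^l=g_{l\bar j}\,\p_{\bar k}\eta^l .
\]
The first identity gives $V\log\det g=-\p_j\eta^j$. Commuting $\bar V$ with $\p_j$, we obtain
\[
\bar VV\log\det g=\p_{\bar k}\eta^j\;\overline{\p_{\bar j}\eta^k}.
\]
At a point where $g$ is the identity, the second identity shows that the right side equals $\sum_{j,k}|\p_{\bar k}\eta^j|^2$. Hence $S\ge0$. If $S=0$, then $\eta$ is holomorphic in $w$ as well as along the leaves, so it is holomorphic.
\end{proof}

\subsection{Integration over the leaves}

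For a $(1,1)$-form $\xi$, let $\tr_\cF\xi$ be the trace of $\xi|_\cF$ with respect to $\omega|_\cF$. On $U$ we have $\xi\wedge\theta^p\wedge\omega^{d-1}=d^{-1}(\tr_\cF\xi)\,\theta^p\wedge\omega^d$.

\begin{lem}\label{lem:int}
Let $H$ be a Hermitian metric on $T^{1,0}X$, and let $\Theta$ be $\sqrt{-1}$ times its Chern curvature. Then
\[
\int_U(\tr_\cF S)\,\theta^p\wedge\omega^d\le\sqrt p\int_U|\tr_\cF\Theta|_H\;\theta^p\wedge\omega^d .
\]
\end{lem}

\begin{proof}
Let $H_N$ be the quotient metric on $N$, and set $f=\log(\det\theta/\det H_N)$ on $U$. Then $e^f$ is the $p$-th elementary symmetric function of the eigenvalues of $\theta$ with respect to $H$. It is therefore smooth on $X$, and it vanishes exactly on $X\setminus U$. Curvature increases in holomorphic quotients, so along the leaves
\[
dd^cf\ge S+\tr(\pi\Theta),
\]
where $\pi$ is the $H$-orthogonal projection onto $\cF^\perp$.

We truncate $f$ from below, as in \cite{BeBe}. Let $\tau$ be a smooth convex function which is constant near $-\infty$ and satisfies $0\le\tau'\le1$. Then $\tau(f)$ is smooth on $X$, and Stokes' theorem gives
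\[
0=\int_Xdd^c\tau(f)\wedge\theta^p\wedge\omega^{d-1}\ge\int_U\tau'(f)\big(S+\tr(\pi\Theta)\big)\wedge\theta^p\wedge\omega^{d-1}.
\]
Now use $|\pi|_H=\sqrt p$ and let $\tau'$ increase to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:holo}}

By Yau's theorem \cite{Yau}, the class of $\omega_t$ contains a Ricci-flat metric. Hence $T^{1,0}X$ is polystable of degree zero for this class \cite{Kob}. By the theorem of Uhlenbeck and Yau \cite{UY}, there is a Hermitian metric $H_t$ on $T^{1,0}X$ whose curvature $\Theta=\Theta_t$ satisfies $\Theta\wedge\omega_t^{m-1}=0$. In view of Lemmas \ref{lem:local} and \ref{lem:int} and the Cauchy-Schwarz inequality, it suffices to prove the following estimate. Its proof compares two instances of the identity behind the Kobayashi-L\"ubke inequality.

\begin{lem}
We have $\int_U|\tr_\cF\Theta_t|^2_{H_t}\,\theta^p\wedge\omega^d\le Ct$.
\end{lem}

\begin{proof}
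At a point of $X$, choose an $\omega$-unitary frame in which $\theta$ is diagonal, with eigenvalues $\lambda_j$, and $\lambda_j=0$ for $j>p$. Let $\Theta_{j\bar k}$ be the endomorphisms which form the components of $\Theta$. Put $\kappa_j=\lambda_j+t$, $\lambda=\lambda_1\cdots\lambda_p$ and $dV=\omega^m/m!$. Expanding the wedge product, and then using $\sum_j\Theta_{j\bar j}/\kappa_j=0$, we get
\begin{align*}
-\tr(\Theta\wedge\Theta)\wedge\frac{\omega_t^{m-2}}{(m-2)!}
&=\kappa_1\cdots\kappa_m\sum_{j,k}\frac{|\Theta_{j\bar k}|^2-\tr(\Theta_{j\bar j}\Theta_{k\bar k})}{\kappa_j\kappa_k}\,dV\\
&=\kappa_1\cdots\kappa_m\sum_{j,k}\frac{|\Theta_{j\bar k}|^2}{\kappa_j\kappa_k}\,dV
\ \ge\ t^{d-2}\lambda\sum_{j,k>p}|\Theta_{j\bar k}|^2\,dV .
\end{align*}
Let $P(t)$ be the integral of the left side. The class of $\tr(\Theta\wedge\Theta)$ does not depend on the Hermitian metric, and $\theta^{p+1}=0$. Hence $P(t)=t^{d-2}P_0+O(t^{d-1})$, where $P_0=0$ if $d=1$, and
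\[
P_0=-\int_X\tr(\Theta\wedge\Theta)\wedge\frac{\theta^p\wedge\omega^{d-2}}{p!\,(d-2)!}\qquad\text{if } d\ge2 .
\]
Expanding this integrand in the same frame gives
\[
P_0=\int_X\lambda\Big(\sum_{j,k>p}|\Theta_{j\bar k}|^2-\Big|\sum_{j>p}\Theta_{j\bar j}\Big|^2\Big)dV .
\]
This formula also holds for $d=1$, when both sides vanish. By subtraction,
\[
\int_U\lambda\,|\tr_\cF\Theta|^2\,dV\le t^{2-d}P(t)-P_0=O(t).
\]
Finally, $\lambda\,dV$ is a constant multiple of $\theta^p\wedge\omega^d$.
\end{proof}

\section{The leaves on a hyperk\"ahler manifold}

From now on $X$ is hyperk\"ahler of dimension $2n$, and $\theta\ge0$ represents a parabolic class $\alpha$.

\subsection{The flat structure}

We recall some facts from \cite{Hu}. The form $q$ is defined over $\QQ$. On $H^{1,1}(X,\RR)$ it has signature $(1,b_2-3)$ and is positive on K\"ahler classes, and this space is orthogonal to $\sigma$ and $\bar\sigma$. In particular $q(\alpha,\omega)>0$. Fujiki's relation states that $\int_X\gamma^{2n}=c_Xq(\gamma)^n$, with $c_X>0$. Expanding $\int_X(\gamma+s\alpha)^{2n}$ in $s$ and polarizing, we find $\int_X\alpha^{n+1}\omega^{n-1}=0$ and
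\begin{equation}\label{eq:fujiki}
\int_X\alpha^n\gamma_1\cdots\gamma_n=c_X'\,q(\alpha,\gamma_1)\cdots q(\alpha,\gamma_n),\qquad \gamma_j\in H^2(X,\CC),
\end{equation}
with $c'_X>0$. Thus $\theta$ has maximal rank $n$. Setting $V_t=\int_X\omega_t^{2n}$, we have
\begin{equation}\label{eq:vol}
ct^n\le V_t\le Ct^n,\qquad V_t^{-1}\omega_t^{2n}\longrightarrow\mu\quad\text{uniformly as } t\to0 .
\end{equation}

The leaves are Lagrangian (compare \cite{V3}). This is clear for $n=1$. For $n\ge2$, the form $\theta^n\wedge\sigma\wedge\bar\sigma\wedge\omega^{n-2}$ is a positive multiple of $|\sigma|_\cF|^2\mu$, and its integral vanishes by (\ref{eq:fujiki}).

Contraction with $\sigma$ therefore identifies $\cF$ with $N^*$. We define a metric on each leaf by $|V|_{\rm fl}=|\iota_V\sigma|_\theta$. In a foliation chart, the Hamiltonian vector fields of $w_1,\dots,w_n$ are holomorphic, span $\cF$ and commute. Their inner products are constant on each plaque. So the metric on each leaf is flat and K\"ahler, and these fields are parallel. Since $\theta\le C\omega$,
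\begin{equation}\label{eq:flat}
|V|_\omega\le C|V|_{\rm fl}\qquad\text{for all } V\in\cF .
\end{equation}

\subsection{Completeness of the leaves}

\begin{prop}\label{prop:complete}
The flat metric on every leaf is complete.
\end{prop}

\begin{proof}
Let $\gamma:[0,T)\to L$ be a unit speed geodesic in a leaf, with $T<\infty$. By (\ref{eq:flat}) it converges to a point $x_0\in X$. If $x_0\in U$, the geodesic extends in a foliation chart. So it suffices to prove that $x_0\in U$.

Take holomorphic Darboux coordinates for $\sigma$ near $x_0$. In the rest of the proof, norms, traces and derivatives are Euclidean in these coordinates. Let $V_1,\dots,V_n$ be a local parallel unitary frame of $L$, continued along $\gamma$, and let $\xi_a=\iota_{V_a}\sigma$. At points of $L$ we have $\theta=\sqrt{-1}\sum\xi_a\wedge\bar\xi_a$, and hence $\tr\theta=\sum|V_a|^2$. The components of $V_a$ are holomorphic on $L$, while $\tr\theta$ is smooth near $x_0$ in $X$. Thus, for $Y$ tangent to $L$,
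\[
\sum_a|\p_YV_a|^2=\p\bar\p(\tr\theta)(Y,\bar Y)\le C|Y|^2 .
\]
Let $V$ be the parallel field tangent to $\gamma$, and let $V'$ be any parallel field. They commute, so
\[
|\p_VV'|=|\p_{V'}V|\le C|V'| .
\]
By Gronwall's inequality, $|V'(\gamma(s))|\ge c\,|V'(\gamma(s_0))|$ for a fixed $s_0$ close to $T$ and all $s\in[s_0,T)$. The constant $c$ is independent of $V'$. Hence $\xi_1,\dots,\xi_n$ stay uniformly linearly independent along $\gamma$, and $\theta$ has rank $n$ at $x_0$.
\end{proof}

Near any point of $U$, the first integrals $w_a$ can be completed to holomorphic Darboux coordinates $(w,z)$, with $\sigma=\sum dw_a\wedge dz_a$. The fields $\p/\p z_a$ are parallel along the leaves. Let $W$ be a small ball in $\{z=0\}$. By Proposition \ref{prop:complete} we can define
\[
\Phi:W\times\CC^n\to U,\qquad \Phi(w,z)=\exp_{(w,0)}\Big(\sum z_a\frac{\p}{\p z_a}\Big),
\]
where $\exp$ is the exponential map of the leaf.

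The leafwise geodesic spray is a holomorphic vector field on the total space of $\cF$, so $\Phi$ is holomorphic. Near $z=0$ it is the inverse of the chart. By analytic continuation,
\begin{equation}\label{eq:darboux}
\Phi^*\sigma=\sum dw_a\wedge dz_a\qquad\text{on } W\times\CC^n .
\end{equation}
In particular $\Phi$ is a local biholomorphism. Each $\Phi(w,\cdot)$ is a local isometry from a Hermitian vector space onto a leaf. After shrinking $W$, it follows from (\ref{eq:flat}) that
\begin{equation}\label{eq:dz}
|\p_{z_a}\Phi|_\omega\le C\qquad\text{on } W\times\CC^n .
\end{equation}

\begin{cor}\label{cor:const}
Every $\theta$-plurisubharmonic function on $X$ is constant on each leaf.
\end{cor}

\begin{proof}
Its composition with $\Phi(w,\cdot)$ is either identically $-\infty$, or plurisubharmonic and bounded above on $\CC^n$.
\end{proof}

\subsection{An area estimate and a Sobolev first integral}

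Fix a nonzero real function $\chi\in C_c^\infty(W)$, and write $d\lambda$ for Lebesgue measure.

\begin{lem}\label{lem:area}
For $R\ge1$,
\[
\int_{W\times\{|z|<R\}}\chi(w)^2\sum_a|\p_{w_a}\Phi|_\omega^2\,d\lambda\le CR^{2n+2}.
\]
\end{lem}

\begin{proof}
Write $\Phi^*\omega=dd^c\phi$ on the convex domain $W\times\CC^n$. Let $\Delta_w=\sum\p_{w_a}\p_{\bar w_a}$, and define $\Delta_z$ in the same way. Set
\[
a(z)=\int_W\chi^2\sum_a|\p_{w_a}\Phi|^2_\omega\,d\lambda(w)=\int_W\chi^2\,\Delta_w\phi\,d\lambda(w)=\int_W\phi\,\Delta_w(\chi^2)\,d\lambda(w).
\]
By (\ref{eq:dz}), $\Delta_z\phi=\sum|\p_{z_a}\Phi|_\omega^2$ is bounded. Hence $|\Delta_za|\le C$, and $C|z|^2-a$ is subharmonic. So the mean of $a$ over $\{|z|<R\}$ is at most $a(0)+CR^2$.
\end{proof}

\begin{prop}\label{prop:sobolev}
Let $A\subset U$ be a nonempty saturated open set. There is a nonzero function $F\in W^{1,2}(X)$ with $F\ge0$, such that $F=0$ almost everywhere outside $A$ and $dF\wedge\theta^n=0$. It satisfies
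\begin{equation}\label{eq:energy}
\int_XdF\wedge d^cF\wedge\omega_t^{2n-1}\le CV_t .
\end{equation}
\end{prop}

\begin{proof}
Choose $W\subset A$, so that the image of $\Phi$ lies in $A$. Let $\tilde\chi$ be a nonzero real smooth function with compact support in the unit ball of $\CC^n$. Define
\[
G_R(w,z)=R^{-n}\chi(w)\tilde\chi(z/R),\qquad F_R(x)=\Big(\sum_{\Phi(y)=x}G_R(y)^2\Big)^{1/2}.
\]
Since $\Phi$ is a local diffeomorphism and $G_R$ has compact support, $F_R$ is locally the Euclidean norm of finitely many smooth functions. It is thus Lipschitz on $X$, with compact support in $A$, and
\[
|dF_R|_\omega^2(x)\le\sum_{\Phi(y)=x}|dG_R|^2_{\Phi^*\omega}(y)\qquad\text{for almost every } x .
\]
By (\ref{eq:darboux}), a constant multiple $dV$ of $(\sigma\wedge\bar\sigma)^n$ pulls back to $d\lambda$. Therefore $\int_XF_R^2\,dV=\int G_R^2\,d\lambda$, which is a positive constant independent of $R$.

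By (\ref{eq:darboux}) again, $dw_a$ and $dz_a$ are, up to sign, the contractions of $\Phi^*\sigma$ with $\p_{z_a}$ and $\p_{w_a}$. Hence
\[
|dw_a|_{\Phi^*\omega}\le C|\p_{z_a}\Phi|_\omega\le C,\qquad |dz_a|_{\Phi^*\omega}\le C|\p_{w_a}\Phi|_\omega .
\]
It follows that
\[
|dG_R|^2_{\Phi^*\omega}\le CR^{-2n}\,\one_{\{|z|<R\}}\Big(1+R^{-2}\chi^2\sum_a|\p_{w_a}\Phi|_\omega^2\Big).
\]
Lemma \ref{lem:area} now gives $\int_X|dF_R|_\omega^2\,dV\le C$. Along a leaf, only the $z$-derivatives of $G_R$ contribute. So the leafwise differential of $F_R$, measured in the flat metrics, has $L^2$ norm $O(1/R)$.

By Rellich's theorem, along some sequence $R\to\infty$ the functions $F_R$ converge to a function $F$, strongly in $L^2(X)$ and weakly in $W^{1,2}(X)$. This limit is nonnegative and nonzero, and it vanishes outside $A$. Its leafwise differential vanishes on $U$, which means that $dF\wedge\theta^n=0$.

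To prove (\ref{eq:energy}), expand $\omega_t^{2n-1}$. The terms containing $\theta^n$ contribute nothing, and every other term contains a factor $t^n$. Now apply (\ref{eq:vol}).
\end{proof}

\section{Separation of leaves by plurisubharmonic functions}

We use Yau's theorem and the following standard facts, all of which can be found in \cite{GZ}. Write $M_t(u)=(\omega_t+dd^cu)^{2n}$.

\begin{enumerate}
\item[(a)] Functions $u_t$ which are $\omega_t$-plurisubharmonic, with $\sup u_t$ bounded, are bounded in $L^1$. Along some sequence $t\to0$ they converge in $L^1$ to a $\theta$-plurisubharmonic function $u$. Along any such sequence, $\sup u_t\to\sup u$.
\item[(b)] For bounded $\omega_t$-plurisubharmonic functions $u$ and $v$, we have $\int_{\{u<v\}}M_t(v)\le\int_{\{u<v\}}M_t(u)$.
\item[(c)] Every $\omega_t$-plurisubharmonic function is a decreasing limit of smooth ones.
\item[(d)] For a continuous function $f$, the largest $\omega_t$-plurisubharmonic function $u\le f$ is continuous, and $M_t(u)$ is supported on $\{u=f\}$.
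\end{enumerate}

\subsection{A maximum principle}

The next lemma adapts the usual proof of the domination principle to the degenerate class $\alpha$.

\begin{lem}\label{lem:max}
If $v$ is $\theta$-plurisubharmonic and $a<\sup_Xv$, then $\mu(\{v\ge a\})>0$.
\end{lem}

\begin{proof}
Suppose not, and replace $v$ by $\max(v-a,0)$. Then $v$ is bounded, it vanishes almost everywhere on $U$, and $\sup v>0$. Fix a smooth volume form $dV$ of total mass one. Solve $M_t(u_t)=V_t\,dV$ with $\sup u_t=0$, and put
\[
v_t=(1-\delta)v+\delta u_t,\qquad E_t=\{v_t>0\}\subset\{v>0\}.
\]
For some $\epsilon>0$, the set $\{v>\epsilon\}$ has positive volume. The $u_t$ are bounded in $L^1$. So for a fixed small $\delta>0$, the volume of $E_t$ is at least $c$ for all $t$. Since $E_t\cap U$ has measure zero, (b) gives
\[
c\,\delta^{2n}V_t\le\int_{E_t}M_t(v_t)\le\int_{E_t}\omega_t^{2n}\le\int_{X\setminus U}\omega_t^{2n}\le Ct^{n+1}.
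\]
For small $t$ this contradicts (\ref{eq:vol}).
\end{proof}

\subsection{Construction of two potentials}

Let $A_1,A_2\subset U$ be disjoint nonempty saturated open sets. In the next proof an auxiliary Monge-Amp\`ere equation controls a Laplacian, a device familiar from \cite{GPS}.

\begin{lem}\label{lem:phi}
There is a bounded $\theta$-plurisubharmonic function $\varphi$ with $\sup\varphi=0$ and $\int_X\varphi\,d\mu<0$.
\end{lem}

\begin{proof}
Choose a smooth function $g$ with $0<g\le1$ and $g\not\equiv1$, which equals $1$ outside $A_2$. Solve
\[
M_t(\varphi_t)=c_t\,g\,\omega_t^{2n},\qquad\sup\varphi_t=0 .
\]
By (\ref{eq:vol}), the normalizing constants $c_t$ converge to $(\int g\,d\mu)^{-1}>1$. The inequality of arithmetic and geometric means then gives an $\epsilon>0$ such that, for small $t$,
\[
dd^c\varphi_t\wedge\omega_t^{2n-1}\ge(c_t^{1/2n}-1)\,\omega_t^{2n}\ge\epsilon\,\omega_t^{2n}\qquad\text{on } A_1 .
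\]
Multiply this by the function $F$ which Proposition \ref{prop:sobolev} assigns to $A_1$, and integrate by parts on $X$. By (\ref{eq:energy}) and the Cauchy-Schwarz inequality,
\[
\epsilon\int_XF\,\omega_t^{2n}\le(CV_t)^{1/2}\Big(\int_Xd\varphi_t\wedge d^c\varphi_t\wedge\omega_t^{2n-1}\Big)^{1/2}.
\]
The last integral is one of the nonnegative terms in
\[
\sum_{k=0}^{2n-1}\int_Xd\varphi_t\wedge d^c\varphi_t\wedge\omega_t^k\wedge(\omega_t+dd^c\varphi_t)^{2n-1-k}=\int_X\varphi_t\big(\omega_t^{2n}-M_t(\varphi_t)\big)\le c_t\int_X|\varphi_t|\,\omega_t^{2n}.
\]
Let $\varphi_0$ be a limit of the $\varphi_t$ as in (a), so that $\sup\varphi_0=0$. Dividing by $V_t$ and using (\ref{eq:vol}), we obtain
\[
0<\epsilon\int_XF\,d\mu\le C\Big(\int_X|\varphi_0|\,d\mu\Big)^{1/2}.
\]
We may take $\varphi=\max(\varphi_0,-1)$.
\end{proof}

\begin{lem}\label{lem:psi}
For $\varphi$ as above, there is a $\theta$-plurisubharmonic function $\psi$ with $\varphi+\psi\le0$ on $X$ and $\sup\psi>0$.
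\end{lem}

\begin{proof}
By (c), there are smooth $\omega_t$-plurisubharmonic functions $f_t\ge\varphi$ with $f_t\to\varphi$ in $L^1$ as $t\to0$. Then $\sup f_t\to0$. Let $\psi_t$ be the largest $\omega_t$-plurisubharmonic function below $-f_t$. It satisfies
\[
-\sup f_t\le\psi_t\le-\varphi .
\]
Let $\psi$ be a limit of the $\psi_t$ as in (a). Then $\psi\ge0$ and $\varphi+\psi\le0$ almost everywhere. These inequalities hold everywhere, because the functions involved are quasi-plurisubharmonic.

Suppose that $\sup\psi=0$. Then $\|\psi_t\|_\infty\to0$ along our sequence. By (d),
\[
\Big|\int_Xf_t\,M_t(\psi_t)\Big|=\Big|\int_X\psi_t\,M_t(\psi_t)\Big|\le\|\psi_t\|_\infty V_t .
\]
On the other hand, integration by parts gives
\[
\int_Xf_t\big(M_t(\psi_t)-\omega_t^{2n}\big)=\sum_{k=0}^{2n-1}\int_X\psi_t\,dd^cf_t\wedge\omega_t^k\wedge(\omega_t+dd^c\psi_t)^{2n-1-k}.
\]
Writing $dd^cf_t=(\omega_t+dd^cf_t)-\omega_t$, we see that the right side is at most $4n\|\psi_t\|_\infty V_t$ in absolute value. Hence $V_t^{-1}\int_Xf_t\,\omega_t^{2n}\to0$. By (\ref{eq:vol}) this means $\int_X\varphi\,d\mu=0$, contrary to Lemma \ref{lem:phi}.
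\end{proof}

\subsection{Proof of Theorem \ref{th:sep}}

The function $\varphi$ of Lemma \ref{lem:phi} is not constant. Put $\epsilon=\frac13\sup\psi$, and define
\[
K_1=\{\varphi\ge-\epsilon\},\qquad K_2=\{\psi\ge2\epsilon\}.
\]
These sets are compact by upper semicontinuity, and disjoint because $\varphi+\psi\le0$. They are saturated by Corollary \ref{cor:const}. They have positive $\mu$-measure by Lemma \ref{lem:max}. \qed

\section{The cohomology class of a saturated set}

We prove Theorem \ref{th:class}. Let $K$ be a saturated Borel set, and put $T=\one_K\theta^n$.

\subsection{Closedness}

In a foliation chart, $T$ is the pull-back of a form of top degree on the transversal. So it is closed on $U$. Consider the smooth function
\begin{equation}\label{eq:u}
u=\frac{\theta^n\wedge\omega^n}{\omega^{2n}}\ge0 .
\end{equation}
We have $U=\{u>0\}$ and $|\theta^n|_\omega\le Cu$. Let $\tau$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $\tau(u/\epsilon)T\to T$ as $\epsilon\to0$, and
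\[
\big|d\big(\tau(u/\epsilon)T\big)\big|\le C|du|\,\one_{\{\epsilon\le u\le2\epsilon\}} .
\]
The right side tends to $0$ in $L^1$. Thus $T$ is closed on $X$.

\subsection{Hodge norms along the collapsing family}

We use the following theorem of Verbitsky \cite{V1} and Looijenga-Lunts \cite{LL}. The Lie algebra $\mathfrak{so}(H^2(X,\RR),q)$ acts on the ring $H^*(X,\RR)$ by derivations which preserve degrees, extending its standard action on $H^2$. Its complexification contains the element $D_0$ which acts on $H^{a,b}$ as multiplication by $(a-b)/2$. The comparison below between $D_0$ and an operator attached to $\alpha$ is in the spirit of Shen and Yin \cite{SY}.

Write $[\omega]=a\alpha+\alpha'$, where $a>0$ and $q(\alpha')=0$. Define $D\in\mathfrak{so}(H^2(X,\RR),q)$ by $D\alpha=\alpha$, $D\alpha'=-\alpha'$, and $D=0$ on the orthogonal complement of these two vectors. Then $D$ commutes with $D_0$. By Witt's theorem it is conjugate to $D_0$ under $SO(H^2(X,\CC),q)$. Consequently $D$ is diagonalizable on $H^{2n}(X,\RR)$, with integer eigenvalues at most $n$. Its eigenspace for the eigenvalue $n$ has dimension $h^{2n,0}=1$, so it is spanned by $\alpha^n$.

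For $s>0$, the operator $g_s=\exp((\log s)D)$ is a ring automorphism which preserves the Hodge decomposition. It also preserves $\int_X$, since a semisimple Lie algebra acts trivially on the line $H^{4n}$. If $s^2=(1+at)/(at)$, then
\[
[\omega_t]=(1+at)\alpha+t\alpha'=st\,g_s[\omega].
\]

For $\beta\in H^{2n}(X,\RR)$, let $\|\beta\|_{\omega_t}$ be the $L^2$ norm of its $\omega_t$-harmonic representative. By Weil's formula for the Hodge star operator, this norm is determined by the cup product, the Hodge decomposition and the K\"ahler class. In the middle degree it does not change when the class is rescaled. Therefore
\[
\|\beta\|_{\omega_t}=\|g_s^{-1}\beta\|_\omega .
\]

Now take $\beta=[T]$. Since $\theta\le\omega_t$, we have $|T|_{\omega_t}\le C$. The harmonic representative minimizes the $L^2$ norm, so
\[
\|g_s^{-1}\beta\|_\omega^2\le CV_t\le Cs^{-2n}\qquad\text{as } t\to0 .
\]
A nonzero component of $\beta$ with eigenvalue $k<n$ would make the left side at least $cs^{-2k}$. This is impossible, because $s\to\infty$. Hence $\beta$ is a multiple of $\alpha^n$. Pairing with $\omega^n$ shows that the factor is $\mu(K)$. \qed

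\section{The case of bounded transverse Ricci curvature}

We prove Theorem \ref{th:ricci}. Its hypothesis and conclusion do not involve $\omega$, so we may take $\omega$ to be Ricci-flat. Its holonomy group is then $Sp(n)$, which acts irreducibly on $T^{1,0}_xX$.

\subsection{The degeneracy locus is analytic}

Let $Z=X\setminus U$ and $h=\log u$, with $u$ as in (\ref{eq:u}). In a foliation chart put $\Omega=dw_1\wedge\dots\wedge dw_n$. Up to an additive constant, $h=\log|\Omega|_\omega^2+w^*\log\det\theta_0$. Hence
\begin{equation}\label{eq:h}
dd^ch=\Xi-\rho\quad\text{on } U,\qquad\text{where }\ \Xi=dd^c\log|\Omega|_\omega^2 .
\end{equation}
The section $\Omega$ of $\Lambda^nT^*X$ is holomorphic. So $\Xi\ge-C\omega$, where $C$ depends only on the curvature of $\omega$. Since $\omega$ is Ricci-flat, the Bochner formula gives
\begin{equation}\label{eq:bochner}
\tr_\omega\Xi=\frac{|\nabla\Omega|^2|\Omega|^2-|\langle\nabla\Omega,\Omega\rangle|^2}{|\Omega|^4}\ge0 .
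\end{equation}
Equality holds throughout $U$ only if the line spanned by $\Omega$, and with it $\cF$, is parallel on $U$.

By hypothesis and (\ref{eq:h}), $dd^ch\ge-C\omega$ on $U$. Also $h\to-\infty$ at $\p U$. Thus $\max(h,-j)$ is $C\omega$-plurisubharmonic on $X$ for every $j$, and so is $h$. As $u$ is smooth and vanishes on $Z$, we have $h\le\log{\rm dist}(\cdot,Z)+C$ when $Z\neq\emptyset$. So the Lelong numbers of $h$ are bounded below by a positive constant on $Z$, and they vanish on $U$. By Siu's theorem on the upper level sets of Lelong numbers \cite{De}, $Z$ is a proper analytic subset of $X$.

\subsection{The class of the transverse Ricci form}

\begin{lem}\label{lem:kappa}
The extension of $\rho$ by zero is a closed current on $X$. Its class is $\kappa\alpha$ for some real number $\kappa\ne0$.
\end{lem}

\begin{proof}
The form $C\theta+\rho$ is closed, positive and bounded on $X\setminus Z$. By the Skoda-El Mir theorem \cite{De}, its extension by zero is closed. Since $Z$ has measure zero, the same holds for $\rho$.

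Let $\beta$ be the class of $C\theta+\rho$. This current has no Lelong numbers, so $\beta$ is nef by Demailly's regularization theorem \cite{De2}. In particular $q(\beta)\ge0$. Since $\rho\wedge\theta^n=0$, formula (\ref{eq:fujiki}) gives $q(\alpha,\beta)=0$. The signature of $q$ on $H^{1,1}(X,\RR)$ now forces $\beta\in\RR\alpha$. Thus $[\rho]=\kappa\alpha$ for some real $\kappa$.

Suppose that $\kappa=0$. The part of the current $dd^ch$ carried by $Z$ is nonnegative, because $h$ is quasi-plurisubharmonic. Hence, by (\ref{eq:h}),
\[
0=\int_Xdd^ch\wedge\omega^{2n-1}\ge\int_U\Xi\wedge\omega^{2n-1}.
\]
By (\ref{eq:bochner}), $\cF$ is parallel on $U$. Every loop based at a point $x\in U$ can be approximated in $C^1$ by loops which avoid $Z$. So $\cF_x$ is invariant under the holonomy group, which contradicts irreducibility.
\end{proof}

\subsection{Proof of Theorem \ref{th:ricci}}

Let $\Pi\subset H^2(X,\RR)$ be the span of the classes of the divisorial components $Z_j$ of $Z$. It is defined over $\QQ$, and it is the kernel of the restriction map $H^2(X,\RR)\to H^2(U,\RR)$. On $U$, the form $\rho/2\pi$ represents the integral class $c_1(N)$. By Lemma \ref{lem:kappa},
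\[
\frac{\kappa}{2\pi}\,\alpha\in\gamma+\Pi\qquad\text{for some }\gamma\in H^2(X,\QQ).
\]
Since $\theta^n$ vanishes on $Z$, we have $\int_{Z_j}\theta^n\wedge\omega^{n-1}=0$. By (\ref{eq:fujiki}), $\Pi$ is orthogonal to $\alpha$. Therefore $q|_\Pi$ is negative semidefinite, with radical $\Pi\cap\RR\alpha$.

If this radical is nonzero, it equals $\RR\alpha$, and it is defined over $\QQ$. If it is zero, then $\kappa\alpha/2\pi$ is the orthogonal projection of $\gamma$ onto $\Pi^\perp$, which lies in $H^2(X,\QQ)$. As $\kappa\ne0$, the class $\alpha$ is rational in both cases. \qed

\section{The problem of semipositivity of parabolic classes}

\subsection{Proof of Theorem \ref{th:main}}

If $\alpha$ is rational, we take for $\Lambda$ the rational line whose real span contains $\alpha$. Suppose that $\alpha$ is irrational.

The function $I=|\rho|_\theta^2$ is smooth on $U$ and constant on each leaf. By Theorem \ref{th:ricci} it is not constant on $U$. So, for a suitable number $a$, the sets $\{I<a\}$ and $\{I>a\}$ are nonempty, open, saturated and disjoint. Theorem \ref{th:sep} provides compact sets $K_1,K_2$ and a nonconstant $\theta$-plurisubharmonic function $\varphi$. The current $\theta+dd^c\varphi$ differs from $\theta$, which proves the last assertion of the theorem.

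Let $E_i$ be the kernel of the restriction map $H^{2n}(X,\CC)\to H^{2n}(X\setminus K_i,\CC)$. It is the annihilator of the image of $H_{2n}(X\setminus K_i,\QQ)$, so it is defined over $\QQ$. The open sets $X\setminus K_1$ and $X\setminus K_2$ cover $X$. Hence the cup product of $E_1$ with $E_2$ is zero. By Theorem \ref{th:class}, and because $\mu(K_i)>0$,
\[
\alpha^n\in E_1\cap E_2 .
\]

Let $\tau$ be a field automorphism of $\CC$, acting on $H^*(X,\QQ)\otimes\CC$ through the second factor. Then $(\tau\alpha)^n\in E_1$, and (\ref{eq:fujiki}) gives
\[
0=\int_X\alpha^n(\tau\alpha)^n=c_X'\,q(\alpha,\tau\alpha)^n .
\]
Since $q$ is defined over $\QQ$, it follows that $q(\tau\alpha,\tau'\alpha)=0$ for all automorphisms $\tau$ and $\tau'$. So the complex span of the classes $\tau\alpha$ is totally isotropic.

This span is stable under ${\rm Aut}(\CC)$. Its reduced echelon basis, relative to a rational basis of $H^2$, is therefore fixed by ${\rm Aut}(\CC)$, and so it is rational. Thus the span equals $\Lambda\otimes\CC$ for a subspace $\Lambda\subset H^2(X,\QQ)$ with $q|_\Lambda=0$. Since $\alpha$ is real, it lies in $\Lambda\otimes\RR$. \qed

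\subsection{Proof of the corollaries}

Let $\alpha$ and $\Lambda$ be as in Theorem \ref{th:main}. An isotropic subspace of $H^{1,1}(X,\RR)$ has dimension at most one, so
\[
(\Lambda\otimes\RR)\cap H^{1,1}(X,\RR)=\RR\alpha .
\]
Thus $\Lambda$ determines the ray of $\alpha$, and there are only countably many choices of $\Lambda$. If $\alpha\in NS(X)_\RR$, then $\RR\alpha=(\Lambda\otimes\RR)\cap NS(X)_\RR$. This is an intersection of two subspaces defined over $\QQ$, so $\alpha$ is rational. This proves Corollary \ref{cor:count}.

On a K3 surface, a nonzero nef class which is not big is parabolic. So the ``only if'' part of Corollary \ref{cor:k3} follows from Corollary \ref{cor:count}. The ``if'' part is the theorem of Filip and Tosatti \cite{FT1} that nef classes on a K3 surface which are big or rational are semipositive. \qed

\end{document}
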